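# Permanence and convergence rates for weakly reversible stochastic reaction networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weakly reversible stochastic mass-action systems were recently proved to be positive recurrent at each fixed volume. We prove that they are permanent uniformly in the volume $V$. The concentrations reach a fixed compact subset of the open orthant in a mean time bounded independently of $V$, and the stationary distribution gives mass at most $e^{-cV}$ to the complement of such a set. We also prove that every weakly reversible system mixes in polynomial time and converges at a stretched-exponential rate, and that this form of rate is optimal. As a by-product we obtain the extended permanence conjecture of Craciun, Nazarov and Pantea in all dimensions.

## 1. Setting and results

A *reaction network* is a finite nonempty set of reactions $y\to y'$ between distinct *complexes* $y,y'\in\mathbb Z_+^d$. It is *weakly reversible* if every reaction lies on a directed cycle of reactions. Write $|\cdot|$ for the $\ell^1$ norm and $\|\cdot\|$ for the maximum norm. Let $Y$ be the largest $|y|$ over the complexes, and let $S$ be the span of the vectors $y'-y$.

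In volume $V\ge1$, the molecule counts $X_t\in\mathbb Z_+^d$ have generator
$$
L\varphi(x)=\sum_{y\to y',\ y\le x}\kappa_{y\to y'}V^{1-|y|}\prod_i\frac{x_i!}{(x_i-y_i)!}\,\big(\varphi(x+y'-y)-\varphi(x)\big).
$$
The corresponding deterministic model is
$$
\dot u=\sum_{y\to y'}\kappa_{y\to y'}u^y(y'-y).\tag{1}
$$
Under weak reversibility, every communicating class $\Gamma$ is closed. Put
$$
\bar x_i=\frac{\max(x_i,1)}V,\qquad \rho(x)=\max_i\max(\bar x_i,1/\bar x_i),\qquad B(R)=\{x\in\Gamma:\rho(x)\le R\}.
$$
For $V>R$, a state $x\in\Gamma$ lies in $B(R)$ exactly when $x/V\in[1/R,R]^d$.

### Previous results

*Recurrence.* Anderson and Kim [2] conjectured that weak reversibility implies positive recurrence. This was proved for two species in [5], and in general by Cappelletti and Cuniberti [3] and by Peng, Deng, Zou and Li [4]. The latter also prove $x!\,\pi(x)\le e^{o(|x|\log|x|)}$ for the stationary distribution $\pi$. These theorems concern a fixed volume and a fixed class, and they state no rate of convergence.

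*Large volume.* Complex-balanced systems have explicit stationary distributions [10]. For these and for birth–death models, $-V^{-1}\log\pi$ converges to a Lyapunov function of (1) [11]. Large deviation estimates are known for strongly endotactic networks without siphons [12]. For general weakly reversible networks, I know of no earlier proof even of tightness as $V\to\infty$.

*Rates.* The speed of convergence is the second question raised in [2, §6]. Exponential ergodicity is known for special classes [13, 14, 15]. It fails in general, and mixing can be polynomially slow [16, 17].

*Deterministic permanence.* Craciun, Nazarov and Pantea [8] conjectured permanence for all endotactic networks with bounded time-varying rates, and proved it for two species. The strongly endotactic case is in [9]. OpenAI [6, 7] proved permanence for weakly reversible networks with constant rates.

### New results

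In Theorem 1, the coefficients $\kappa_{y\to y'}$ may be arbitrary predictable processes with values in $[1/K,K]$.

**Theorem 1 (stochastic permanence).** Fix a weakly reversible network and $K\ge1$. There are positive constants $A,c,V_0$ and $R_1\le R_2$ such that the following holds for every $V\ge V_0$ and every class $\Gamma$ with $B(K)\neq\emptyset$. The process does not explode, and:

- **(a)** From any $x\in\Gamma$, the mean time to reach $B(R_1)$ is at most $\rho(x)^A$.
- **(b)** From any $x\in B(R_1)$, the probability of leaving $B(R_2)$ by time $T$ is at most $(1+T)e^{-cV}$.
- **(c)** For all $x\in\Gamma$ and $T\ge0$,
$$\mathbb E_x\int_0^T\mathbf 1\{X_t\notin B(R_2)\}\,dt\le\rho(x)^A+(1+T)e^{-cV}.$$

In particular, for constant rates the stationary distribution on $\Gamma$ satisfies
$$
\pi_V\big\{x:\ x/V\notin[1/R_2,R_2]^d\big\}\le e^{-cV}.
$$

The order $e^{-cV}$ is optimal, since $0\rightleftharpoons A$ with unit rates has $\pi_V(0)=e^{-V}$. Some condition on $\Gamma$ is necessary, since $A\rightleftharpoons2A$ has the class $\{0\}$.

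**Corollary (large-volume limit).** Fix a weakly reversible network with constant rates. Let $o_V/V\to u_0\in(0,\infty)^d$, let $\Gamma_V$ be the class of $o_V$, and put $\mathcal P=(u_0+S)\cap(0,\infty)^d$.

- **(a)** The laws of $x/V$ under $\pi_V$ are tight as $V\to\infty$. Every limit is an invariant measure of (1) with compact support in $\mathcal P$. If an equilibrium $u_*$ attracts all of $\mathcal P$, the laws converge to $\delta_{u_*}$.
- **(b)** Every sequence $V\to\infty$ has a subsequence along which $-V^{-1}\log\pi_V(x_V)\to I(u)$ whenever $x_V\in\Gamma_V$ and $x_V/V\to u\in\mathcal P$. The function $I$ is finite, locally Lipschitz and nonincreasing along (1). Its minimum is $0$, and $I\ge c$ outside a compact subset of $\mathcal P$.

**Theorem 2 (rate of convergence).** Every weakly reversible network has an exponent $\alpha>0$ with the following property. For any constant rates, volume and class $\Gamma$, there is $C_0$ such that
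$$
\|P_t(x,\cdot)-\pi\|_{TV}\le e^{-t^\alpha}\qquad\text{for all }x\in\Gamma,\ t\ge C_0(1+|x|)^{1/\alpha}.
$$
No single $\alpha>0$ works for all networks, even with two species.

A network is *endotactic* if, whenever $p\in\mathbb R^d$ and a reaction satisfies $p\cdot(y'-y)>0$, some reaction $v\to v'$ satisfies $p\cdot(v'-v)<0$ and $p\cdot v>p\cdot y$. Weakly reversible networks are endotactic.

**Theorem 3 (extended permanence conjecture).** Fix an endotactic network, $K\ge1$ and $o\in(0,\infty)^d$. There is $R$ such that, for all measurable rates $\kappa_{y\to y'}(t)\in[1/K,K]$, every solution of (1) starting in $(o+S)\cap(0,\infty)^d$ is global and eventually remains in $[1/R,R]^d$.

### Method and credit

Our certificates resemble the exponential barrier certificates of Feng, Chen, Xue, Sankaranarayanan and Zhan [1]. There, a vector of nonnegative functions satisfies a coupled linear drift inequality. This yields an exponential supermartingale that controls late times, while a maximal inequality controls the finite horizon. We use this pairing in Step 2 of Section 6. We construct a similar vector for every weakly reversible network; see (8).

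The main new step is Lemma 2, which constructs the components. Local potentials for *nonnegative* weights, where the species of positive weight are abundant, appear in [3, 4]. At fixed volume, the shell drift of [4] is close to our Proposition 4(iii). Uniformity in $V$ requires *negative* weights, and these fall on exactly the species that may be absent. We treat all weights at once by minimax duality.

Lemma 3 is a version of the affine approximation lemma of [6], which [3, 4] also use to add local potentials. Theorem 3 needs only this lemma, and its method is that of [6, 7].

We often use Dickson's lemma: every subset of $\mathbb Z_+^d$ has finitely many minimal elements. Drift inequalities below hold simultaneously for all coefficients in $[1/K,K]$. Dynkin's formula is applied to nonnegative functions by stopping on finite sets and using Fatou's lemma.

## 2. A certificate for one direction

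**Lemma 1 (rounding).** Let $Q\subset\mathbb R$ be countable and compact. Let $D=-D$ be a finite set of reals containing $0$. There is a map $\theta:Q\to\mathbb R$ with finite range such that $s\le\theta(s)\le s+1$ and
$$
s'-s\le a\ \Longrightarrow\ \theta(s')-\theta(s)\le a\qquad(s,s'\in Q,\ a\in D).
$$

*Proof.* A *ray* is an infinite sequence of distinct reals with consecutive differences in $D$. Encode a ray by its first point and its increments. Distinctness depends only on the increments and is a closed condition on $D^{\mathbb N}$. So the rays in a compact set form a compact space. Consequently, if every member of a chain of compact sets contains a ray, so does their intersection.

Suppose $Q$ contains a ray. By Zorn's lemma, it has a minimal compact subset containing one. This subset is countable, so it has an isolated point. Deleting that point leaves a compact set containing a tail of the ray, a contradiction.

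Hence $J=Q+[-\delta,0]$ contains no ray for some $\delta\in(0,1]$. Join two points of $J$ when their difference lies in $D$. By König's lemma, all components of this graph are finite. Let $T$ be the union of the components meeting $\delta\mathbb Z$. Then $T$ is finite and meets $[s-\delta,s]$ for every $s\in Q$. Put
$$t(s)=\max\{t\in T:t\le s\},\qquad\theta(s)=t(s)+1.$$

Suppose $s'-s\le a$, so that $t(s')-a\le s$. If $t(s')-a<s-\delta$, then $t(s')-a<t(s)$. Otherwise $t(s')-a$ lies in $J$, hence in $T$, and again it is at most $t(s)$. ∎

For $p\in\mathbb R^d$, let $\Omega_p$ be the set of states $x$ from which some $x'$ with $p\cdot x'\le p\cdot x-2$ is reachable. Adding molecules preserves reaction paths, so $\Omega_p$ is upward closed.

**Lemma 2.** Let the network be weakly reversible and let $p\in\mathbb R^d$. There is an integer $k=k(p)\ge2$ with the following property. For every $N\ge k$ and every finite $\Omega\subset\Omega_p$, there is $g:\mathbb Z_+^d\to[N^{-k},1]$ such that
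$$
\mathcal Dg(x,\lambda):=\sum_{y\to y',\ y\le x}\lambda_{y\to y'}\Big(N^{p\cdot(y'-y)/2}g(x+y'-y)-g(x)\Big)\le-N^{-k}
$$
for all $x\in\Omega$ and all $\lambda$ with $|\log_N\lambda_{y\to y'}-p\cdot y|\le1/k$ for every reaction.

*Proof.* **Step 1: duality.** Suppose the claim fails for every $k$, with witnesses $N=N_k\ge k$ and $\Omega_k$. The expression $\mathcal Dg$ is linear in $\lambda$, so only the vertices of the box of rates matter. It is also linear in $g$, and only finitely many values of $g$ are involved. The minimax theorem gives a probability measure $\mu=\mu_k$ on the admissible pairs $(x,\lambda)$ such that
$$
\int\mathcal Dg\,d\mu>-N^{-k}\qquad\text{for every }g:\mathbb Z_+^d\to[N^{-k},1].\tag{2}
$$
Pass to a subsequence along which
$$
f_0(z)=\lim_k\big(-2\log_N\mu\{x\ge z\}\big)\in[0,\infty]
$$
exists for every $z\in\mathbb Z_+^d$. The function $f_0$ is nondecreasing. All asymptotics below refer to this subsequence.

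Since $\Omega_p$ has finitely many minimal elements, one of them, $z_0$, has $f_0(z_0)=0$. Fix a reaction path $z_0,\dots,z_n$ with $p\cdot z_n\le p\cdot z_0-2$. Let $P$ be the largest $|p\cdot y|$ over the complexes, and put
$$
\beta=\max_jp\cdot(z_j-z_0)+2P+1,\qquad M=\beta+2P+1,\qquad f=\min(f_0,M).
$$

**Step 2: a test function.** If finite points $z^{(j)}$ converge to $z\in(\mathbb Z_+\cup\{\infty\})^d$, monotonicity gives
$$f(z^{(j)})\to\sup\{f(z'):z'\in\mathbb Z_+^d,\ z'\le z\}.$$
The space $(\mathbb Z_+\cup\{\infty\})^d$ is compact and countable. So the closure $Q$ of the range of $f$ is compact and countable.

Apply Lemma 1 with $D=\{p\cdot(y-v):y,v\text{ complexes}\}$, and put $h=\theta\circ f$. Then $h$ is nondecreasing, has finite range, and satisfies $f\le h\le f+1$. Define
$$U(x)=p\cdot x-f(x),\qquad H(x)=p\cdot x-h(x).$$
For $r\in\mathbb Z_+^d$ and complexes $y,v$, the contrapositive of Lemma 1 gives
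$$
H(r+v)>H(r+y)\ \Longrightarrow\ U(r+v)>U(r+y).\tag{3}
$$

Take $g=N^{-h/2}$, which is allowed in (2) for large $k$. The term of $\mathcal Dg$ belonging to $y\to y'$ equals
$$
\lambda_{y\to y'}N^{-h(x)/2}\big(N^{(H(x+y'-y)-H(x))/2}-1\big).
$$
Write $\int\mathcal Dg\,d\mu=\Sigma^+-\Sigma^-$, separating the positive and the negative terms.

**Step 3: negative terms.** Suppose a reaction $v\to v'$ strictly lowers $H$ at $z=r+v$, and $f(z)<M$. We claim that
$$
\Sigma^-\ge N^{e(r,v)+o(1)},\qquad e(r,v):=p\cdot v-\tfrac12\big(f(z)+h(z)\big)=\tfrac12\big(U(z)+H(z)\big)-p\cdot r.\tag{4}
$$
The set $\{x\ge z:h(x)>h(z)\}$ has finitely many minimal elements $z'$. Each satisfies $f_0(z')\ge f(z')>f(z)=f_0(z)$. Therefore
$$\mu\{x\ge z:\ h(x)=h(z)\}=N^{-f(z)/2+o(1)}.$$
At every such $x$, the reaction $v\to v'$ is enabled. Since $h$ is nondecreasing, it lowers $H$ at $x$ at least as much as at $z$. This proves (4).

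We use weak reversibility in the following form.

> (∗) If $y\to y'$ changes $H$ at $r+y$, then some reaction $v\to v'$ strictly lowers $H$ at $r+v$, and $H(r+v)\ge\max\{H(r+y),H(r+y')\}$.

To see this, take a cycle through $y\to y'$. Choose an edge of the cycle that leaves the set where $H(r+\cdot)$ attains its maximum on the cycle.

We have $H(z_n)\le p\cdot z_0-2$ and $H(z_0)\ge p\cdot z_0-1$. Apply (∗) to the first step of the path that changes $H$. The resulting state $z=r+v$ has $H(z)\ge H(z_0)$, so
$$f(z)\le h(z)\le p\cdot(z-z_0)+1\le\beta<M.$$
By (4),
$$
\Sigma^-\ge N^{-P-\beta+o(1)}.\tag{5}
$$

**Step 4: positive terms.** Apply Dickson's lemma to the finitely many superlevel sets of $h$. It gives an integer $m$ with $h(x)=h(x\wedge m)$, where the minimum is coordinatewise. The point $x\wedge(m+Y)$ therefore determines which reactions are enabled at $x$, and the values of $h$ before and after each of them.

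Group the positive terms by this point, written $r+y$, and by the reaction $y\to y'$. The number of groups is finite and independent of $k$. Since $\mu\{x\ge r+y\}\le N^{-f(r+y)/2+o(1)}$, a group contributes at most $N^{e'+o(1)}$, where
$$
e'=\tfrac12\big(U(r+y)+H(r+y')\big)-p\cdot r.
$$
Choose $v\to v'$ by (∗). Then $H(r+v)\ge H(r+y')>H(r+y)$, and (3) gives $e'<e(r,v)$. There are two cases.

- If $f(r+v)<M$, the group is $o(\Sigma^-)$ by (4).
- If $f(r+v)=M$, then $e'<P-M=-P-\beta-1$, and the group is $o(\Sigma^-)$ by (5).

Thus $\Sigma^+=o(\Sigma^-)$, and $\int\mathcal Dg\,d\mu\le-N^{-P-\beta-1}$ for large $k$. This contradicts (2). ∎

## 3. Selecting finitely many directions

Fix $a\le b$. For $u\in[0,\infty)^d$, let $w_i(u)$ be the point of $[a,b]$ nearest to $\log_Nu_i$, with $w_i=a$ if $u_i=0$.

A *label* is a pair $(p,c)$. Its *slope* $p$ lies in $[a,b]^d$. Its *offset* $c=c(N)$ is a finite, possibly empty, sum of powers $N^s$ with $s<b$. Its *value* at $u$ is $p\cdot u-c$.

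**Lemma 3 (after [6]).** For any function $\varepsilon:[a,b]^d\to(0,\infty)$, there are a finite set $\mathcal A$ of labels and $\gamma>0$ such that the following holds for all large $N$ and all $u\in[0,\infty)^d$. If the value of $(p,c)\in\mathcal A$ at $u$ is within $N^{a+\gamma}$ of the largest value, then
$$\|w(u)-p\|<\varepsilon(p).$$
The set $\mathcal A$ is invariant under permutations of coordinates. It contains $(a\mathbf 1,0)$ and a label of slope $b\mathbf 1$.

We call a label within this margin *nearly maximal*.

*Proof.* If $d=0$ or $a=b$, one label suffices. Otherwise we induct on $d$. By decreasing $\varepsilon$, we may assume it is permutation invariant.

For $t\in[a,b]$, apply the induction hypothesis on $[a,t]^{d-1}$ with tolerance $q\mapsto\varepsilon(t,q)/2$. This gives $\mathcal A_t$ and $\gamma_t$. Choose $\delta_t>0$ so small that:

- $2\delta_t<\varepsilon(t,q)$ for every slope $q$ of $\mathcal A_t$;
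- all exponents in the offsets of $\mathcal A_t$ are below $t-\delta_t$;
- $I_t=(t-\delta_t,t+\delta_t)$ contains no point of $\{a,b\}\setminus\{t\}$.

Take a minimal subcover of $[a,b]$ by these intervals. Its centres are $a=t_0<\dots<t_m=b$, and consecutive intervals overlap. Choose $s_j\in I_{t_{j-1}}\cap I_{t_j}\cap(t_{j-1},t_j)$ for $1\le j\le m$.

Tier $0$ is the single label $(a\mathbf 1,0)$. For $j\ge1$, tier $j$ consists of the labels $((t_j,q),\,c'+N^{s_j})$ with $(q,c')\in\mathcal A_{t_j}$, together with their coordinate permutations. Its offsets are $(1+o(1))N^{s_j}$, and it contains a label of slope $t_j\mathbf 1$. Let $\mathcal A$ be the union of the tiers. Take $\gamma>0$ smaller than $s_1-a$ and than all $\gamma_{t_j}$ and $\delta_{t_j}$.

Let $(p,c)$ in tier $j$ be nearly maximal at $u$. Put $\delta=\delta_{t_j}$ and $\omega=\max_iw_i$. If $j<m$, comparison with the label of slope $t_{j+1}\mathbf 1$ gives $(t_{j+1}-t_j)|u|=O(N^{s_{j+1}})$. If $j>0$, comparison with $(a\mathbf 1,0)$ gives $(b-a)|u|\ge N^{s_j}-N^{a+\gamma}$. Hence $|\omega-t_j|<\delta$ for large $N$, uniformly in $u$.

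By symmetry, assume that $p=(t_j,q)$ comes from $(q,c')\in\mathcal A_{t_j}$. Let $u_i$ be a largest coordinate of $u$. If $p_i=t_j$, we may swap $u_1$ and $u_i$ and so assume $w_1=\omega$. Otherwise, comparison with the label having $p_1$ and $p_i$ swapped gives
$$(t_j-p_i)(u_i-u_1)\le N^{a+\gamma},$$
so $\omega\le w_1+\gamma+o(1)$. In both cases $|w_1-t_j|<2\delta<\varepsilon(p)$.

Finally, $(q,c')$ is nearly maximal in $\mathcal A_{t_j}$ at $(u_2,\dots,u_d)$. So $|\min(w_l,t_j)-p_l|<\varepsilon(p)/2$ for $l\ge2$. Since $w_l<t_j+\delta$, we get $|w_l-p_l|<\varepsilon(p)$. ∎

## 4. An exponential certificate at each scale

**Proposition 4.** Every weakly reversible network has constants $\eta\in(0,\frac12)$ and $C\ge Y+1$ with the following property. For each $K$ there is $N_0$ such that, for all $N\ge N_0$, all $V\ge1$ and all classes $\Gamma$ with $B(K)\ne\emptyset$, some $F_N:\Gamma\to(0,\infty)$ satisfies the following, where $G=\max(N^\eta,V/N)$:

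- **(i)** $F_N\le e^{-G}$ on $B(N^\eta)$.
- **(ii)** $F_N\ge1$ outside $B(N^{1/2})$.
- **(iii)** $LF_N\le-VN^{-C}F_N+Ve^{-G}$ on $B(N^{1+\eta})$.
- **(iv)** $F_N(x')\le N^CF_N(x)$ for every transition $x\to x'$.
- **(v)** $\big|\,2\log_NF_N(x)-|x|\,\big|\le VN^{1-\eta}$ on $\Gamma$.

*Proof.* Fix $o\in B(K)$. Throughout, "large $N$" refers to a threshold depending only on the network and $K$.

**Step 1: the labels.** Put $\varepsilon(0)=\frac14$. For $p\in[-1,1]^d\setminus\{0\}$ put
$$
\varepsilon(p)=\tfrac14\min\Big\{\frac1{Yk(p)},\ \min_{p_i\ne0}|p_i|\Big\}.
$$
For each $a\in[-1,0]$, Lemma 3 on $[a,1]^d$ gives $\mathcal A_a$ and $\gamma_a$. Choose $\eta_a\in(0,\frac12)$ smaller than $\gamma_a/3$, than $\varepsilon(p)/2$ for every slope $p$ of $\mathcal A_a$, and than $1-s$ for every exponent $s$ in its offsets.

Finitely many intervals $(a-\eta_a,a+\eta_a)$ cover $[-1,0]$. Over these finitely many families, let $\eta$ be the least $\eta_a$ and let $k$ be the largest $k(p)$. Both depend only on the network.

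Given $V$ and $N$, choose one of these $a$ within $\eta_a$ of $a^*=-\min(1,\log_NV)$. We evaluate the labels of $\mathcal A_a$ at $u=x/V$. After multiplication by $V$, the margin of Lemma 3 is
$$
\Theta=VN^{a+\gamma_a}\ge N^{2\eta}\max(1,V/N)\ge N^\eta G.
$$
Truncating $\log_N\bar x_i$ to $[-1,1]$ is the same as truncating $\log_N(x_i/V)$ to $[a^*,1]$. The result is within $\eta_a$ of $w_i(x/V)$. Hence
$$
\|\log_N\bar x-p\|<2\varepsilon(p)\quad\text{if }(p,c)\text{ is nearly maximal at }x\in B(N^{1+\eta}).\tag{6}
$$

On $B(N^\eta)$, no label of nonzero slope is nearly maximal, since (6) would give $\|p\|<3\varepsilon(p)<\|p\|$. This set contains $o$ for large $N$, so labels of slope zero exist. Let $c_0$ be their least offset. Outside $B(N^{1/2})$ we have $\|w\|>\frac12-\eta_a>\varepsilon(0)$, so no label of slope zero is nearly maximal there.

Enumerate the labels of nonzero slope as $(p^j,c_j)$, $j\ge1$, and put
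$$\ell_j(x)=p^j\cdot x-V(c_j-c_0),\qquad\Phi=\max(0,\max_j\ell_j).$$
We have shown that
$$
\max_j\ell_j<-\Theta\ \text{ on }B(N^\eta),\qquad\max_j\ell_j>\Theta\ \text{ outside }B(N^{1/2}).\tag{7}
$$

**Step 2: the components.** Fix $j$ and write $p=p^j$. Let $\Omega^j$ be the finite set of $x\in B(N^{1+\eta})$ with $\ell_j(x)\ge\Phi(x)-\Theta$. For $x\in\Omega^j$ and large $N$, (6) gives the following.

- If $p_i>0$, then $\bar x_i\ge N^{p_i/2}$, so $x_i-o_i\ge V(N^{p_i/2}-K)$.
- If $p_i<0$, then $1/V\le\bar x_i\le N^{-|p_i|/2}$. So $V\ge N^{|p_i|/2}>K$ and $o_i-x_i\ge V/(2K)$.

Thus $p\cdot(x-o)\ge2$ for large $N$. Since $o$ is reachable from $x$, we get $\Omega^j\subset\Omega_p$.

The rate of an enabled reaction with source $y$ lies between $K^{-1}Y^{-Y}V\bar x^y$ and $KV\bar x^y$. By (6), for large $N$ the enabled rates on $\Omega^j$, divided by $V$, satisfy the hypothesis of Lemma 2. Let $g_j$ be the function given by that lemma, and put
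$$
\psi_j=N^{\ell_j/2}g_j,\qquad F_N=\sum_j\psi_j.
$$
Then $L\psi_j\le-VN^{-k}\psi_j$ on $\Omega^j$.

**Step 3: the coupled inequality.** A transition multiplies $\psi_j$ by at most $N^{Y+k}$, which gives (iv). On $B(N^{1+\eta})$, the total rate is at most $VN^{2Y+1}$. On $B(N^{1+\eta})\setminus\Omega^j$,
$$\psi_j\le N^{(\Phi-\Theta)/2}\le N^{k-\Theta/2}(1+F_N).$$
So there is $C'$, depending only on the network, such that throughout $B(N^{1+\eta})$
$$
L\psi_j\le-VN^{-k}\psi_j+VN^{C'-\Theta/2}\Big(1+\sum_l\psi_l\Big).\tag{8}
$$
Summing over $j$ and using $\Theta\ge N^\eta G$ gives (iii), with $C=Y+k+1$.

Properties (i) and (ii) follow from (7) and $N^{-k}\le g_j\le1$. For (v), note that $p^j\cdot x\le|x|$, with equality for the slope $\mathbf 1$, and that all offsets are $o(N^{1-\eta})$. ∎

## 5. Proof of Theorem 1 and the Corollary

We enlarge $N_0$ when needed, depending only on the network and $K$. In particular, the total rate on $B(N)$ is at most $VN^C$ for $N\ge N_0$.

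**Part (a).** Put $N_j=N_0^{2^j}$, $R_1=N_0^{1/2}$, and
$$
\varphi_j=\log(1+F_{N_j}),\qquad W=\sum_{j\ge0}N_j^{4C+4}\varphi_j.
$$
We may assume $\sum_jN_j^{4C+4}e^{-N_j^\eta}\le1$. By (i), the terms with $N_j^\eta\ge\rho(x)$ then sum to at most $1$. Bound the other terms by (v), using $N_j<\rho(x)^{1/\eta}$ and $|x|\le dV\rho(x)$. This gives a constant $A$ with
$$W(x)\le V\rho(x)^A\qquad\text{outside }B(R_1).$$

Let $x\notin B(R_1)$, and let $J$ be the least index with $\rho(x)\le N_J$. Then $\rho(x)>N_J^{1/2}$, so $F_{N_J}(x)\ge1$ by (ii). For $j\ge J$, concavity of the logarithm and (iii) give
$$
L\varphi_j(x)\le-VN_j^{-C}\frac{F_{N_j}(x)}{1+F_{N_j}(x)}+Ve^{-N_j^\eta}.
$$
For $j<J$, property (iv) gives $L\varphi_j(x)\le VN_J^C\,C\log N_j$. The weights of these terms are at most $N_J^{2C+2}$, and $JC\log N_J\le N_J$. Therefore
$$
LW(x)\le V\big(N_J^{3C+3}-\tfrac12N_J^{3C+4}+1\big)\le-V.
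$$
The set $B(R_1)$ is finite, so $LW$ is bounded above on $\Gamma$. By (v), $W$ has finite sublevel sets. Hence the process does not explode. Dynkin's formula bounds the mean hitting time of $B(R_1)$ by $W(x)/V$, which proves (a).

**Part (b).** Fix $N=R_1^{1/\eta}$ and $R_2=N^{1/2}$. Put $\varphi=\min(F_N,1)$ and $\delta=Ve^{-V/N}$.

If $F_N(x)<1$, then $x\in B(R_2)$ by (ii), and $L\varphi(x)\le LF_N(x)\le\delta$ by (iii). At all other states, $L\varphi\le0$. Moreover, $\varphi\le\delta$ on $B(R_1)$ and $\varphi=1$ outside $B(R_2)$. Dynkin's formula bounds the exit probability by $\delta(1+T)$. This proves (b) with $c=1/(2N)$ and $V_0$ large.

**Part (c).** Let $\sigma_1$ be the hitting time of $B(R_1)$. Let $\tau_n$ be the first exit from $B(R_2)$ after $\sigma_n$, and let $\sigma_{n+1}$ be the next visit to $B(R_1)$. The argument for (b) gives
$$
\mathbb P(\tau_n\le T)\le\delta\,\mathbb P(\sigma_n\le T)+\delta\,\mathbb E[\tau_n\wedge T-\sigma_n\wedge T].
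$$
For $n\ge2$, the event $\sigma_n\le T$ implies $\tau_{n-1}\le T$. Take $V_0$ so large that $\delta\le\frac12$. Summing over $n\le n_0$ and letting $n_0\to\infty$ gives
$$\sum_n\mathbb P(\tau_n\le T)\le2\delta(1+T).$$

One jump multiplies $\rho$ by at most $1+Y$. By (a), each interval $[\tau_n,\sigma_{n+1}]$ has conditional mean length at most $((1+Y)R_2)^A$. Time outside $B(R_2)$ is spent only in these intervals or before $\sigma_1$. This proves (c) for large $V_0$.

For constant rates, divide by $T$ and let $T\to\infty$. The ergodic theorem gives the bound on $\pi_V$. ∎

**Proof of the Corollary.** Choose $K$ so that Theorem 1 applies for all large $V$. Solutions of (1) in $\mathcal P$ are global and stay in $\mathcal P$, by Section 7. Kurtz's theorem [18] then says that $X_0/V\to u\in\mathcal P$ implies $X_t/V\to u(t)$ in probability, for each $t$.

(a) Theorem 1 gives tightness and compact support in $\mathcal P$. For bounded continuous $\varphi$, stationarity gives
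$$\int\varphi(x/V)\,d\pi_V=\int\mathbb E_x\varphi(X_t/V)\,d\pi_V.$$
By Kurtz's theorem, every limit measure is invariant. If $u_*$ attracts $\mathcal P$, letting $t\to\infty$ identifies the limit as $\delta_{u_*}$.

(b) By weak reversibility, the semigroup generated by the reaction vectors is a lattice $\Lambda$ spanning $S$. Fix a compact convex set $Q\subset(0,\infty)^d$. Let $x,x'\in VQ$ be states with $x'-x\in\Lambda$. Approximate the segment between them by points of $x+\Lambda$ at bounded spacing, and write each difference as a bounded sum of reaction vectors. For large $V$, this gives a reaction path of length $O(|x-x'|)$ within bounded distance of the segment.

Along this path all rates are of order $V$. For each step $z\to z'$, the balance equation at $z'$ therefore gives $\pi_V(z')\ge c_Q\pi_V(z)$, with $c_Q>0$ independent of $V$.

It follows that $\Gamma_V/V$ approximates every point of $\mathcal P$, and that $-V^{-1}\log\pi_V$ is locally Lipschitz in $x/V$, uniformly in $V$. By Theorem 1, some state in $B(R_2)$ has mass at least $V^{-d-1}$ for large $V$. The Arzelà–Ascoli theorem gives a subsequential limit $I$ with minimum $0$. Theorem 1 also gives $I\ge c$ outside $[1/R_2,R_2]^d$.

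Finally, let $x_V/V\to u$. By stationarity and Kurtz's theorem, the ball of radius $\delta V$ about $Vu(t)$ has mass at least $\pi_V(x_V)/2$ for large $V$. It contains $O(V^d)$ states. Letting $V\to\infty$ and then $\delta\to0$ gives $I(u(t))\le I(u)$. ∎

## 6. Proof of Theorem 2

The bound is standard when $\Gamma$ is finite, so let $\Gamma$ be infinite. Absorb the volume into the rate constants, so that $V=1$. Choose $K$ so that Proposition 4 applies. Put $m=C/\eta$, which depends only on the network.

**Step 1: a global certificate.** Let $F=3+\sum_{N\ge N_0}F_N$, summed over integers. The series converges by (i). Let $n=|x|$ be large. By (v),
$$F(x)\ge F_n(x)\ge n^{(1-o(1))n/2}.$$
Split the sum into three ranges.

- If $N\ge n^{1/\eta}$, then $F_N(x)$ and $LF_N(x)$ are at most $e^{-N^\eta}$, by (i) and (iii).
- If $n^{1/(1+\eta)}\le N<n^{1/\eta}$, then $LF_N(x)\le-n^{-m}F_N(x)+e^{-N^\eta}$, by (iii).
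- If $N<n^{1/(1+\eta)}$, then $F_N(x)\le n^{(1+o(1))n/(2+2\eta)}$ by (v), and $LF_N(x)\le n^{O(1)}F_N(x)$ by (iv). These terms, and their drifts, total at most $e^{-n}F(x)$.

Thus $LF\le-\frac12n^{-m}F$ and $\log F\ge n$ for large $n$. So for some $b>0$,
$$
LF\le-\frac{F}{2(\log F)^m}+b\qquad\text{on }\Gamma.\tag{9}
$$
Properties (i) and (v) also give $\log F(x)=O((1+|x|)^{1/\eta})$. By (9), Dynkin's formula and the ergodic theorem, $\pi(F/(\log F)^m)\le2b$. In particular, $\pi(F^{1/2})<\infty$.

**Step 2: coupling.** Run two independent copies $Z=(X,X')$, with generator $L_2$ and meeting time $\tau$. Put $H_0(x,x')=F(x)+F(x')$. By (9),
$$L_2H_0\le-\frac{H_0}{4(\log H_0)^m}+2b\,\mathbf 1_E$$
for some finite set $E$.

Let $\chi(z)=\mathbb E_z\int_0^\tau\mathbf 1_E(Z_s)\,ds$. From each point of $E$, the copies meet within unit time with probability bounded below. Hence $\chi$ is bounded. Off the diagonal, $L_2\chi=-\mathbf 1_E$. So $H=H_0+2b\chi$ satisfies
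$$L_2H\le-c_1H/(\log H)^m$$
off the diagonal, for some $c_1\in(0,1]$.

Let $\sigma$ be the first time at which $H(Z)>e^M$. The maximal inequality gives $\mathbb P_z(\sigma<\tau)\le H(z)e^{-M}$. Up to time $\sigma\wedge\tau$, the process $e^{c_1M^{-m}t}H(Z_t)$ is a supermartingale. Since $H\ge1$,
$$
\mathbb P_z(\tau>t)\le H(z)\big(e^{-M}+e^{-c_1M^{-m}t}\big).
$$
Choose $M=t^{1/(m+1)}$. A probability is at most its square root, so we may take square roots of the bound and integrate over $x'\sim\pi$. The coupling inequality gives
$$
\|P_t(x,\cdot)-\pi\|_{TV}\le C_1F(x)^{1/2}\exp\big(-\tfrac{c_1}2t^{1/(m+1)}\big).
$$
Together with the bound on $\log F$, this proves the estimate with $\alpha=\eta/(2m+2)$.

**Step 3: optimality.** For an integer $l\ge1$, consider
$$0\rightleftharpoons A+B,\qquad lB\rightleftharpoons(l+1)B$$
with unit rates and $V=1$. Boundary traps of this kind are studied in [16, 17]. The chain is irreducible on $\mathbb Z_+^2$, and $\pi(i,j)=e^{-2}/(i!\,j!)$.

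Let $T_n=\{(n+j,j):j\ge0\}$, so that $\pi(T_n)\ge e^{-2}/n!$. Only the second pair of reactions can leave $T_n$, and it requires $j\ge l$. The stationary flux out of $T_n$, which equals the flux into it, is therefore at most
$$\frac{2e^{-1}}{(n+l)!}\le2e\,n^{-l}\pi(T_n).$$
For fixed $x\notin T_n$, this gives $\pi(x)P_t(x,T_n)\le2e\,t\,n^{-l}\pi(T_n)$. Take $n=\lceil(4et/\pi(x))^{1/l}\rceil$. For large $t$,
$$
\|P_t(x,\cdot)-\pi\|_{TV}\ge\tfrac12\pi(T_n)\ge\exp\big(-O(t^{1/l}\log t)\big).
$$
So this network requires $\alpha\le1/l$. ∎

## 7. Proof of Theorem 3

Write $\mathcal P=(o+S)\cap(0,\infty)^d$ and $Q(R)=[1/R,R]^d$.

Let $p\notin S^\perp$. Since the network is endotactic, some reaction $v\to v'$ has $p\cdot(v'-v)<0$. Choose one that maximizes $p\cdot v$. Every reaction with $p\cdot(y'-y)>0$ then has $p\cdot y<p\cdot v$. So there are $\varepsilon(p)>0$ and $C(p)$ such that, for large $N$ and all coefficients in $[1/K,K]$,
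$$
\|\log_Nu-p\|<\varepsilon(p)\ \Longrightarrow\ p\cdot\dot u\le-N^{-C(p)}.\tag{10}
$$
For every $p\ne0$, including $p\in S^\perp$, also require $0<\varepsilon(p)\le\frac14\min_{p_i\ne0}|p_i|$. Put $\varepsilon(0)=\frac14$. Apply Lemma 3 on $[-1,1]^d$, and let $\eta$ be the least tolerance of a selected slope. Let $N\ge N_0$, where $N_0$ is large in terms of the network, $K$ and $o$.

As in Section 4, only labels of slope zero are maximal on $Q(N^\eta)$, and none of them is maximal outside $Q(N^{1/4})$. Let $c_0$ be their least offset, and put
$$
\Phi_N(u)=c_0+\max_{(p,c)}(p\cdot u-c)\ge0,\qquad Z_N=\{u\in\mathcal P:\Phi_N(u)=0\}.
$$
Then $\mathcal P\cap Q(N^\eta)\subset Z_N\subset Q(N^{1/4})$.

Suppose a label of slope $p\ne0$ is maximal at $u\in\mathcal P\cap Q(N)$. Whenever $p_i\ne0$, the difference $u_i-o_i$ has the sign of $p_i$. So $p\cdot(u-o)>0$. Since $u-o\in S$, we have $p\notin S^\perp$, and (10) applies.

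Along a solution, $\Phi_N$ is absolutely continuous, and almost everywhere its derivative is $p\cdot\dot u$ for a maximal label. Therefore, while the solution is in $\mathcal P\cap Q(N)$, the function $\Phi_N$ is nonincreasing. While $\Phi_N$ is also positive, it decreases at a rate bounded away from zero. In particular, a solution starting in $Z_N$ remains in $Z_N$ and is global.

Put $N_j=N_0^{2^j}$. Every point of $\mathcal P$ lies in some $Z_{N_j}$. A solution in $Z_{N_{j+1}}$ remains in $Q(N_j)$, so it enters $Z_{N_j}$ in finite time. By descending induction, every solution enters $Z_{N_0}\subset Q(N_0^{1/4})$ and stays there. ∎

**Scope.** The constants come from compactness arguments and are not explicit. The constant $C_0$ in Theorem 2 may depend on the volume. We do not claim that the limit $I$ in the Corollary is unique.
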